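\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clai}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exe}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\lie}{\mathfrak{l}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\lead}{\operatorname{lead}}
\newcommand{\Fol}{\text{\rm F\o l}}

\begin{document}
\title{Asymptotic isoperimetry in residually nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Grigorchuk and Pansu conjectured that the F\o lner function of a
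finitely generated group is either polynomial or at least exponential.
We prove this for all residually nilpotent groups, where the known
general lower bound was $e^{\sqrt n}$. The main step is a universal
inequality: if the pro-$p$ completion of $G$ is not $p$-adic analytic
for some prime $p$, then for every finite generating set and every
nonempty finite subset $A$,
$$|\partial A|\geq \frac{|A|}{4\log_2|A|+2}.$$
This is optimal up to the factor $4$. We deduce the conjectured gap for
return probabilities in the same class of groups, and a lower bound for
the volume of every sphere. We also show that the Coulhon--Saloff-Coste
inequality is not sharp in any residually nilpotent group of
intermediate growth.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Boundary of a subset and isoperimetric profile}

Let $G$ be a group generated by a finite set $S$, not necessarily
symmetric. The boundary of a finite subset $A\subset G$ is
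$$\partial A=\partial_SA=\{g\in A:\ sg\notin A\text{ for some }s\in S\}.$$
For symmetric $S$, its cardinality is comparable to that of the boundary
used by Tessera \cite{Tes}, in the Cayley graph with edges $\{g,sg\}$.
The profile and the F\o lner function are
$$I(t)=\inf_{|A|\geq t}|\partial A|,\qquad
\Fol(n)=\inf\{|A|:\ |\partial A|\leq |A|/n\},$$
where $A$ is finite and nonempty. We write $f\preceq g$ if
$f(t)\leq Cg(Ct)$ for some $C$ and all large $t$.

\begin{defn}
We say that $G$ has property {\bf (Log)} if there is $c>0$ such that
every nonempty finite $A\subset G$ satisfies
$$|\partial A|\geq \frac{c\,|A|}{\log_2(2|A|)}.$$
\end{defn}

This property does not depend on $S$ (Section \ref{stab}). It implies
$I(t)\succeq t/\log t$ and $\Fol(n)\succeq e^n$.

\subsection{Volume of balls and the gap conjectures}

When we speak of balls, $S$ is assumed symmetric. Let $B_r$ be the closed
ball of radius $r$ about the identity, let $V(r)=|B_r|$, and let
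$\phi(t)=\min\{r:V(r)\geq t\}$. Coulhon and Saloff-Coste \cite{CS} proved
that in every infinite finitely generated group there is $c>0$ such that
\begin{equation}\label{strong}
|\partial A|\geq \frac{c\,|A|}{\phi(2|A|)}
\end{equation}
for all nonempty finite $A$. Following \cite{Tes}, we call this the strong
isoperimetric inequality.

In polynomial growth, \eqref{strong} determines the profile and balls are
asymptotically isoperimetric \cite{Tes}; see also \cite{Muk} for recent
work on this case. In exponential growth, \eqref{strong} is exactly (Log).
In intermediate growth it is weaker than (Log).

Grigorchuk and Pansu conjectured that this loss does not really occur:
\emph{the F\o lner function of a finitely generated group which is not
virtually nilpotent is at least exponential.} They also conjectured that
the return probability of the simple random walk on such a group decays
at least as fast as $\exp(-cn^{1/3})$. Both conjectures are recorded in
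\cite{Gri2}, together with Grigorchuk's conjecture that such a group
satisfies $V(r)\succeq e^{\sqrt r}$.

The conjecture on growth was proved for residually-$p$ groups by
Grigorchuk \cite{Gri1}, and for residually nilpotent groups by Lubotzky
and Mann \cite{LM}. Through \eqref{strong}, it gives
$\Fol(n)\succeq e^{\sqrt n}$ and return probability at most
$C\exp(-cn^{1/5})$. To our knowledge, these were the best bounds valid
throughout either class. Better bounds are known for particular groups,
by arguments using their special structure; see \cite{Ers,EZ}.

\subsection{Contents of the article}

Our main result proves the F\o lner conjecture for residually nilpotent
groups and their iterated extensions.

\begin{thm}\label{gap}
Let $G$ be a finitely generated group which is residually nilpotent or,
more generally, has a finite subnormal series whose factors are
residually nilpotent or finite. Then either $G$ is virtually nilpotent,
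or $G$ has property {\rm (Log)}.
\end{thm}

\begin{exe}
The theorem applies to every finitely generated group acting faithfully
on the binary rooted tree, since such a group is residually-$2$. It also
applies to finitely generated residually supersolvable groups, whose
commutator subgroups are residually nilpotent.
\end{exe}

Theorem \ref{gap} rests on an inequality with explicit constants. Fix a
prime $p$, let $J$ be the augmentation ideal of $\F_p[G]$, and consider
the graded algebra
$$\gr\F_p[G]=\bigoplus_{i\geq0}J^i/J^{i+1}.$$
Let $\lie_p(G)$ be the Lie subalgebra generated by $J/J^2$ under the
bracket $[x,y]=xy-yx$ alone, without taking $p$-th powers.

\begin{thm}\label{ineq}
Let $G$ be a group, finite or infinite, with a finite generating set $S$.
Let $p$ be a prime, and let $q,n$ be integers with $2\leq q\leq p$ and
$1\leq n\leq\dim\lie_p(G)$. Then every nonempty finite $A\subset G$
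satisfies
$$\frac{|\partial A|}{|A|}\geq\frac{n-\log_q|A|}{(q-1)\,n^2}.$$
\end{thm}

\begin{cor}\label{univ}
Suppose that for some prime $p$, the pro-$p$ completion of the finitely
generated group $G$ is not $p$-adic analytic. Then for every finite
generating set $S$ and every nonempty finite $A\subset G$,
$$|\partial A|\geq\frac{|A|}{4\log_2|A|+2}.$$
This holds in particular for every residually-$p$ group of intermediate
growth.
\end{cor}

The constants do not depend on $G$, $S$ or $p$. The lamplighter group
shows that $4$ cannot be replaced by a number smaller than $1$.

\begin{cor}\label{conseq}
Let $G$ be as in Theorem \ref{gap} and not virtually nilpotent, and let
$S$ be symmetric. There are $c,C>0$ such that the following hold.
\begin{itemize}
\item[(i)] The simple random walk is at its starting point at time $2n$
with probability at most $C\exp(-cn^{1/3})$.
\item[(ii)] For every $r\geq1$, we have
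$|B_r\smallsetminus B_{r-1}|\geq cV(r)/\log_2(2V(r))$.
\item[(iii)] If $G$ has intermediate growth, then
$I(t)\phi(t)/t\to\infty$. Thus the strong isoperimetric inequality is not
sharp.
\end{itemize}
\end{cor}

Part (i) is the second conjecture of Grigorchuk and Pansu for these
groups. Summing (ii) over $r$ gives back $V(r)\succeq e^{\sqrt r}$. We do
not settle the conjectures for arbitrary groups: the method needs large
nilpotent quotients, and says nothing about simple groups, for instance.

Here is the plan of the proof. A subset of $G$ with small boundary
degenerates to a subspace $W$ of $\gr\F_p[G]$ which is almost invariant
under the generators. We look for $n$ linearly independent Lie elements,
each moving $W$ at most about $n$ times as much as the generators do. The
obvious estimate for an iterated bracket is exponential in its length.
Section \ref{general} obtains a linear estimate by differentiating along
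a generic path and computing ranks over a division ring of differential
operators. This is the main new step. In Section \ref{monomials}, we
replace $W$ by a set of lattice points and deduce Theorem \ref{ineq} from
an entropy inequality. Section \ref{link} proves Theorem \ref{gap}, and
Section \ref{last} contains the remaining consequences and some examples.

Several ingredients come from earlier work. The use of $\gr\F_p[G]$ and
of Lazard's theorem is due to Grigorchuk \cite{Gri1}, and the passage from
residually-$p$ to residually nilpotent groups follows \cite{LM}. Almost
invariant subspaces of algebras, and their degenerations, were studied by
Bartholdi \cite{Bar}, Gromov \cite{Gro} and D'Adderio \cite{DA}. Entropy
inequalities are used in this context in \cite{Gro}. Claim \ref{indep} is
an algebraic form of a principle from control theory, namely that generic
controls are nonsingular \cite{Son}. The count in Claim \ref{rank} is in
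the spirit of Nisan's rank bound for branching programs \cite{Nis}.

\section{Almost invariant subspaces: a general setting}\label{general}

In this section $k$ is any field, $U$ is a unital associative
$k$-algebra, and $(x_s)_{s\in S}$ is a finite family in $U$. We denote by
$\lie$ the Lie subalgebra which this family generates. If $E$ is a
$k$-vector space and $R$ is a $k$-algebra, we write $E_R=E\otimes_kR$.

\begin{prop}\label{key}
Let $W'\subset W$ be finite-dimensional subspaces of $U$ such that
$x_sW'\subset W$ for all $s\in S$, and let $\delta=\dim W/W'$. There are a
field extension $K$ of $k$ and elements $Y_0,Y_1,\ldots$ of $\lie_K$ with
the following properties.
\begin{itemize}
\item[(i)] For every integer $n\leq\dim\lie$, the elements
$Y_0,\ldots,Y_{n-1}$ are linearly independent over $K$.
\item[(ii)] For every $j\geq0$, the subspace
$\{w\in W_K:\ Y_jw\in W_K\}$ has codimension at most $(2j+1)\delta$ in
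$W_K$.
\end{itemize}
\end{prop}

The elements $(\ad x)^jy$, for fixed $x,y$ in the span of the $x_s$,
would satisfy (ii). However, they fail to be independent when $\ad x$ is
nilpotent. We therefore let $x$ depend on time.

\subsection{A generic path}

Let $K=k(\xi_{s,i}:\ s\in S,\ i\geq0)$ be a field of rational functions
in independent variables. Let $\tau$ be the $k$-derivation of $K$ given by
$\tau\xi_{s,i}=\xi_{s,i+1}$, and let $\tau_{s,i}$ be the partial
derivative with respect to $\xi_{s,i}$. These derivations act on $U_K$
through the second tensor factor, and they preserve $\lie_K$. Put
$$X=\sum_{s\in S}x_s\otimes\xi_{s,0},\qquad
\nabla Z=\tau Z+[X,Z]\quad(Z\in\lie_K),\qquad Y_j=\nabla^jX.$$

\begin{clai}\label{indep}
The elements $Y_j$ satisfy {\rm (i)}.
\end{clai}

\begin{proof}
Suppose that $Y_m$ belongs to the $K$-span $E$ of $Y_0,\ldots,Y_{m-1}$.
We shall show that $E=\lie_K$, so that $m\geq\dim\lie$.

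Since $\nabla(fZ)=\tau(f)Z+f\nabla Z$ for $f\in K$, the operator $\nabla$
preserves $E$. By induction, $Y_j$ involves only the variables
$\xi_{s,i}$ with $i\leq j$. So for $i\geq m$, the derivation $\tau_{s,i}$
kills $Y_0,\ldots,Y_{m-1}$, and therefore preserves $E$.

Evaluating on the variables, we see that the derivation
$[\tau_{s,i},\tau]$ equals $\tau_{s,i-1}$ if $i\geq1$, and $0$ if $i=0$.
Moreover $[\tau_{s,i},\ad X]=\ad(\tau_{s,i}X)$. Hence
$$[\tau_{s,i},\nabla]=\tau_{s,i-1}\quad(i\geq1),\qquad
[\tau_{s,0},\nabla]=\ad x_s.$$
A commutator of two additive maps preserving $E$ also preserves $E$. By
descending induction on $i$, all the $\tau_{s,i}$ preserve $E$, and then
so do all the $\ad x_s$. Finally $X\in E$, so $x_s=\tau_{s,0}X\in E$ for
every $s$. Thus $E$ contains all iterated brackets of the $x_s$, and
$E=\lie_K$.
\end{proof}

Note that this argument is valid in every characteristic.

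\subsection{The linear estimate}

\begin{clai}\label{rank}
The elements $Y_j$ satisfy {\rm (ii)}.
\end{clai}

\begin{proof}
Let $K[t;\tau]$ be the ring of skew polynomials in which
$tf-ft=\tau(f)$ for $f\in K$. It is a Noetherian domain, so it has a
division ring of fractions $\D$ \cite[Chapters 1 and 2]{MR}. The field
$k$ is central in $\D$. We regard the algebra $U_\D$ as a right vector
space over $\D$. Left multiplication by any element of $U_\D$ is then
$\D$-linear.

Set $T=1\otimes t+X\in U_\D$. For $Z\in\lie_K$, we have
$TZ-ZT=\nabla Z$. Consequently
\begin{equation}\label{binom}
Y_j=\sum_{i=0}^jc_i\,T^{j-i}XT^i,\qquad c_i=(-1)^i\binom ji.
\end{equation}
The hypothesis on $W'$ gives $XW'_\D\subset W_\D$. Left multiplication by
$1\otimes t$ preserves $W_\D$, so we also have $TW'_\D\subset W_\D$.

For $w\in W_\D$, define
$$u_i=T^iw\quad(0\leq i\leq j),\qquad v_0=c_0Xu_0,\qquad
v_i=Tv_{i-1}+c_iXu_i\quad(1\leq i\leq j).$$
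These vectors depend $\D$-linearly on $w$, and $v_j=Y_jw$ by
\eqref{binom}. Impose on $w$, in this order, the $2j+1$ conditions
$$u_0\in W'_\D,\ \ldots,\ u_j\in W'_\D,\qquad
v_0\in W'_\D,\ \ldots,\ v_{j-1}\in W'_\D.$$
At each step, the preceding conditions ensure that the vector in question
already belongs to $W_\D$. So the new condition is the vanishing of a
linear map with values in $W_\D/W'_\D$, and it lowers the dimension by at
most $\delta$. When all the conditions hold, $v_j\in W_\D$. Therefore the
$\D$-linear map
$$W_\D\longrightarrow U_\D/W_\D,\qquad w\longmapsto Y_jw$$
has rank at most $(2j+1)\delta$.

Choose $k$-bases of $W$ and $U/W$. Since $Y_j\in U_K$, the matrix of this
map has entries in $K$, and finitely many of them are nonzero. It is also
the matrix of the corresponding map $W_K\to U_K/W_K$. Gaussian
elimination over $K$ shows that its ranks over $K$ and over $\D$ agree.
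This proves the claim, and with it Proposition \ref{key}.
\end{proof}

\section{From subsets of a group to sets of monomials}\label{monomials}

\subsection{The graded group algebra}\label{algebra}

Let $G$ be generated by the finite set $S$, let $p$ be a prime, and put
$U=\gr\F_p[G]$. Let $x_s$ be the class of $s-1$ in $J/J^2$. These
elements span $J/J^2$. So they generate $U$ as an algebra, and
$\lie_p(G)$ as a Lie algebra.

The dimension subgroups are $D_i=\{g\in G:\ g-1\in J^i\}$. Each $G/D_i$ is
a finite $p$-group. The map $g\mapsto g-1$ identifies $D_i/D_{i+1}$ with a
subspace $L_i$ of $J^i/J^{i+1}$. We use the following classical theorem.

\begin{thm}[Jennings, Quillen \cite{Jen,Qui}]\label{JQ}
The space $L=\bigoplus_{i\geq1}L_i$ is a restricted Lie subalgebra of
$U$, and $U$ is its restricted enveloping algebra.
\end{thm}

The coproduct $\Delta g=g\otimes g$ maps $J^i$ into
$\sum_{a+b=i}J^a\otimes J^b$. So it induces an algebra homomorphism
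$\Delta:U\to U\otimes U$. From
$$\Delta(g-1)=(g-1)\otimes1+1\otimes(g-1)+(g-1)\otimes(g-1),$$
we get $\Delta z=z\otimes1+1\otimes z$ for all $z\in L$.

\subsection{The subspace attached to a subset}

In this subsection and the next, $G$ is a finite $p$-group, so that $J$
is nilpotent.

\begin{lem}\label{degen}
For every subset $A\subset G$, there are subspaces $W'\subset W$ of $U$
such that
$$\dim W=|A|,\qquad \dim W/W'=|\partial A|,\qquad
x_sW'\subset W\quad(s\in S),\qquad \Delta W\subset W\otimes W.$$
\end{lem}

\begin{proof}
For a subspace $E$ of $\F_p[G]$, set
$$\gr E=\bigoplus_i\big((E\cap J^i)+J^{i+1}\big)/J^{i+1}\subset U.$$
Since $J$ is nilpotent, $\dim\gr E=\dim E$. Let $E$ and $E'$ be the spans
of $A$ and of $A\smallsetminus\partial A$, and put $W=\gr E$ and
$W'=\gr E'$. These have the required dimensions. If $v\in E'\cap J^i$,
then $(s-1)v\in E\cap J^{i+1}$. Hence $x_sW'\subset W$.

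As $E$ is spanned by group elements, $\Delta E\subset E\otimes E$. Choose
a basis of $\F_p[G]$ such that $E$ and each of the $J^i$ are spanned by
subsets of this basis. The tensor products of basis vectors have the same
property with respect to $E\otimes E$ and the tensor filtration. So
$\gr(E\otimes E)=W\otimes W$, and the last assertion follows.
\end{proof}

\subsection{Leading exponents}

We now prove Theorem \ref{ineq} for finite $p$-groups. Let $A$, $q$, $n$
be as in its statement, and write $\delta=|\partial A|$. Apply Proposition
\ref{key} to the subspaces given by Lemma \ref{degen}. By (i), there is a
basis $e_1,\ldots,e_N$ of $L_K$ with $e_j=Y_{j-1}$ for $1\leq j\leq n$.
By (ii), for these $j$, the subspace
$$W_j=\{w\in W_K:\ e_jw\in W_K\}$$
has codimension at most $(2j-1)\delta$ in $W_K$.

The algebra $U_K$ is the restricted enveloping algebra of $L_K$. By the
restricted Poincar\'e--Birkhoff--Witt theorem \cite[Chapter V, \S7]{Jac},
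the monomials
$$e^a=e_1^{a_1}\cdots e_N^{a_N},\qquad a\in\{0,\ldots,p-1\}^N,$$
form a basis of $U_K$. Write $|a|=\sum_i a_i$, and let $1_j$ be the $j$-th
unit vector of $\Z^N$. Since brackets and $p$-th powers of elements of
$L_K$ lie in $L_K$, reordering the factors gives
\begin{equation}\label{pbw}
e_je^b\equiv
\begin{cases}e^{b+1_j}&\text{if }b_j\leq p-2,\\ 0&\text{if }b_j=p-1,\end{cases}
\end{equation}
modulo the span of the $e^c$ with $|c|\leq|b|$.

Order $\Z^N$ first by $|a|$, then lexicographically. This order is
translation invariant. For nonzero $u\in U_K$, let $\lead u$ be the
largest exponent which occurs in $u$. For a subspace $E$, let $\lead E$ be
the set of all $\lead u$ with $0\neq u\in E$; it has exactly $\dim E$
elements. Put $M=\lead W_K$, so that $|M|=|A|$.

\begin{clai}\label{updown}
Let $1\leq j\leq n$.
\begin{itemize}
\item[(a)] If $a\in M$ and $a_j\geq1$, then $a-1_j\in M$.
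\item[(b)] If $a\in\lead W_j$ and $a_j\leq p-2$, then $a+1_j\in M$.
\end{itemize}
\end{clai}

\begin{proof}
Since $\Delta e_i=e_i\otimes1+1\otimes e_i$ for all $i$, we have
$$\Delta e^a=\sum_b\ \prod_i\binom{a_i}{b_i}\ e^b\otimes e^{a-b}.$$
Let $\lambda$ be the linear form on $U_K$ which gives the coefficient of
$e_j$. The map $\theta=(\lambda\otimes\mathrm{id})\Delta$ sends $e^a$ to
$a_je^{a-1_j}$. It preserves $W_K$, because
$\Delta W_K\subset W_K\otimes_K W_K$. If $\lead w=a$ and
$1\leq a_j\leq p-1$, then $a_j\neq0$ in $K$, so
$\lead\theta w=a-1_j$. This proves (a).

For (b), take $w\in W_j$ with $\lead w=a$. Then $e_jw\in W_K$, and
\eqref{pbw} shows that $\lead(e_jw)=a+1_j$.
\end{proof}

Fix $j\leq n$. Call a \emph{$j$-line} any nonempty intersection of $M$
with a line parallel to $1_j$. By (a), the $j$-th coordinate ranges over
an interval $\{0,\ldots,h\}$ on each $j$-line. If the $j$-line has fewer
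than $q$ points, then $h\leq p-2$. In that case, by (b), its top point
does not belong to $\lead W_j$. Now
$$|M\smallsetminus\lead W_j|\leq(2j-1)\delta.$$
So the $j$-lines with fewer than $q$ points contain altogether at most
$(q-1)(2j-1)\delta$ points.

Let $a$ be a uniformly distributed random point of $M$, and let $H$ denote
Shannon entropy in base $q$. Conditionally on all its other coordinates,
$a$ is uniform on its $j$-line. Hence
$$H\big(a_j\mid (a_i)_{i\neq j}\big)\geq1-(q-1)(2j-1)\frac{\delta}{|A|}.$$
By the chain rule, and because conditioning does not increase entropy,
$$\log_q|A|=H(a)\geq\sum_{j=1}^nH\big(a_j\mid a_1,\ldots,a_{j-1}\big)
\geq\sum_{j=1}^nH\big(a_j\mid(a_i)_{i\neq j}\big)
\geq n-(q-1)n^2\frac{\delta}{|A|}.$$
This is Theorem \ref{ineq} for finite $p$-groups.

\subsection{Passing to arbitrary groups}

\begin{lem}\label{quot}
Let $\psi$ be a nonincreasing real function on $[1,\infty)$. Let $Q$ be
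either a quotient of $G$, generated by the image of $S$, or the subgroup
generated by a subset of $S$. If $|\partial A|\geq\psi(|A|)|A|$ for all
nonempty finite $A\subset Q$, then the same holds in $G$.
\end{lem}

\begin{proof}
Let $A\subset G$ be finite and nonempty. It is enough to find finite
subsets $A_i$ of $Q$ such that
$$\sum_i|A_i|=|A|,\qquad \sum_i|\partial A_i|\leq|\partial A|.$$
If $Q$ is a subgroup, intersect $A$ with the cosets $Qg$, and translate
each piece on the right into $Q$.

If $\pi:G\to Q$ is a quotient map, put $f(u)=|A\cap\pi^{-1}(u)|$, and
$A_i=\{u:f(u)\geq i\}$ for $i\geq1$. A point $u$ lies in $\partial A_i$
for exactly $\max_s\big(f(u)-f(\pi(s)u)\big)_+$ values of $i$. On the
other hand, for each $s$, at least $f(u)-f(\pi(s)u)$ elements $g$ of
$A\cap\pi^{-1}(u)$ satisfy $sg\notin A$. Summing over $u$ gives the
result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ineq}]
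Let $Q=G/D_{m+1}$. The kernel of $\F_p[G]\to\F_p[Q]$ is contained in
$J^{m+1}$, so the two graded algebras agree in degrees at most $m$. Hence
$\dim\lie_p(Q)\geq n$ when $m$ is large enough. The theorem holds for the
finite $p$-group $Q$, and Lemma \ref{quot} transfers it to $G$.
\end{proof}

\section{Link between the profile and the algebraic structure}\label{link}

\subsection{The universal inequality}

We need Lazard's criterion for analyticity \cite{Laz}, in the following
form \cite[Theorems 11.4 and 7.19]{DDMS}. \emph{If $G$ is finitely
generated and $D_i=D_{i+1}$ for some $i\geq1$, then the pro-$p$ completion
of $G$ has finite rank. It is then $p$-adic analytic, and it has a
faithful linear representation over $\Z_p$.}

\begin{lem}\label{lazard}
If $\lie_p(G)$ is finite-dimensional, then the pro-$p$ completion of $G$
is $p$-adic analytic and linear over $\Z_p$.
\end{lem}

\begin{proof}
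Let $L'$ be the span of the elements $z^{p^i}$, where $i\geq0$ and $z$ is
a homogeneous element of $\lie_p(G)$. It is a restricted subalgebra of
$L$, by the identity $[z^p,w]=(\ad z)^pw$ and Jacobson's formula for the
$p$-th power of a sum. It contains the $x_s$, so it generates $U$. By
Theorem \ref{JQ} and the Poincar\'e--Birkhoff--Witt theorem, $L'=L$. If
$\lie_p(G)$ is finite-dimensional, it follows that $L_i=0$ for every large
$i$ prime to $p$. So Lazard's criterion applies.
\end{proof}

We also use the theorems of Milnor, Wolf and Tits \cite{Mil,Wol,Tit}:
\emph{a finitely generated group of subexponential growth which is
virtually solvable, or linear over a field, is virtually nilpotent.}

\begin{proof}[Proof of Corollary \ref{univ}]
By Lemma \ref{lazard}, $\lie_p(G)$ is infinite-dimensional. Put
$\ell=\log_2|A|$, and apply Theorem \ref{ineq} with $q=2$ and
$n=\lfloor2\ell\rfloor+1$. As $2\ell<n\leq2\ell+1$, we get
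$$\frac{|\partial A|}{|A|}\geq\frac{n-\ell}{n^2}\geq\frac1{2n}
\geq\frac1{4\ell+2}.$$
A residually-$p$ group embeds in its pro-$p$ completion. If this
completion is analytic, it is linear, and so the group cannot have
intermediate growth. This proves the last assertion.
\end{proof}

\subsection{Stability of (Log)}\label{stab}

The function $g\mapsto|gA\smallsetminus A|$ is subadditive, is invariant
under inversion, and is at most $|\partial_SA|$ on $S$. So if the elements
of another finite generating set $S'$ have length at most $m$ with respect
to $S$, then $|\partial_{S'}A|\leq m|S'|\,|\partial_SA|$. Thus (Log) does
not depend on the generating set.

By Lemma \ref{quot}, a finitely generated group has (Log) as soon as one
of its quotients, or one of its finitely generated subgroups, has (Log).
By \eqref{strong}, every group of exponential growth has (Log).

\subsection{Residually nilpotent groups}

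\begin{prop}\label{resnil}
A finitely generated residually nilpotent group $G$ without property
{\rm (Log)} is virtually nilpotent.
\end{prop}

\begin{proof}
For each prime $p$, let $G_p$ be the image of $G$ in its pro-$p$
completion. This is the largest residually-$p$ quotient of $G$. By
Corollary \ref{univ}, the completion is analytic, hence linear. Since $G$
has subexponential growth, $G_p$ is virtually nilpotent.

Finitely generated nilpotent groups are residually finite, and finite
nilpotent groups are direct products of $p$-groups. So $G$ embeds in
$\prod_pG_p$.

Let $(\gamma_i)$ be the lower central series of $G$. A finitely generated
torsion-free nilpotent group is residually-$2$ \cite{Gru}. So the quotient
of $G/\gamma_i$ by its torsion subgroup is a quotient of $G_2$. Therefore
the Hirsch lengths of the groups $G/\gamma_i$ are bounded, and
$\gamma_m/\gamma_{m+1}$ is finite for some $m$.

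Let $p$ be a prime not dividing its order, and let $P$ be a finite
$p$-group which is a quotient of $G$. The group
$\gamma_m(P)/\gamma_{m+1}(P)$ is a $p$-group and a quotient of
$\gamma_m/\gamma_{m+1}$, so it is trivial. As $P$ is nilpotent,
$\gamma_m(P)=1$. Hence $G_p$ is nilpotent of class less than $m$ for all
but finitely many $p$. So $\prod_pG_p$ is the product of a nilpotent group
and finitely many virtually nilpotent groups, and $G$ is virtually
nilpotent.
\end{proof}

\subsection{Extensions}

Recall Rosset's theorem \cite{Ros}: \emph{if $G$ is finitely generated of
subexponential growth and $G/N$ is solvable, then $N$ is finitely
generated.} Passing to a subgroup of finite index, we see that it is
enough for $G/N$ to be virtually solvable.

\begin{proof}[Proof of Theorem \ref{gap}]
Suppose that $G$ does not have (Log). In particular it has subexponential
growth. We argue by induction on the length of the subnormal series, the
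case of the trivial group being clear. Let $N$ be the term following $G$
in the series.

The quotient $G/N$ does not have (Log). So it is virtually nilpotent,
either because it is finite or by Proposition \ref{resnil}. By Rosset's
theorem, $N$ is finitely generated. It does not have (Log) either, so it
is virtually nilpotent by induction. Thus $G$ is an extension of two
virtually polycyclic groups, and so is virtually polycyclic. Having
subexponential growth, it is virtually nilpotent.
\end{proof}

\section{What can be said about balls, and examples}\label{last}

\subsection{Consequences of (Log)}

\begin{proof}[Proof of Corollary \ref{conseq}]
By Theorem \ref{gap}, $G$ has (Log). On a Cayley graph, this inequality
implies the bound $C\exp(-cn^{1/3})$ for return probabilities
\cite[\S14]{Woe}, which is (i). Part (ii) follows from
$\partial B_r\subset B_r\smallsetminus B_{r-1}$. Finally, subexponential
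growth means that $\phi(t)/\log t\to\infty$, whereas
$I(t)\succeq t/\log t$. This gives (iii).
\end{proof}

\begin{rem}
By (ii), $\ln V(r)-\ln V(r-1)\geq c/\log_2(2V(r))$. Summing over
$1\leq r\leq R$, we get $\ln V(R)\cdot\log_2(2V(R))\geq cR$. This recovers
the growth bound of \cite{Gri1,LM}.

In a group attaining that bound, some balls would be optimal at every
scale. Indeed, suppose that $G$ has (Log) and that $\ln V(r)\leq C\sqrt r$
for all $r$. For each integer $R\geq1$, some $r\in(R,2R]$ satisfies
$$\frac{|\partial B_r|}{V(r)}\leq\ln V(r)-\ln V(r-1)
\leq\frac{C\sqrt{2R}}{R}\leq\frac{2C^2}{\ln V(r)}.$$
Together with (Log), this gives $|\partial B_r|\leq C'I(V(r))$, where $C'$
does not depend on $R$.
\end{rem}

\subsection{Sharpness}

\begin{exe}
Let $G=(\Z/2)\wr\Z$, generated by the shift $t$ and the lamp $a$. This
group is residually-$2$ and contains an infinite elementary abelian
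$2$-group. So it is not linear in characteristic $0$, and Corollary
\ref{univ} applies to it.

Let $E$ be the subgroup generated by the elements $t^{-i}at^i$ for
$1\leq i\leq m$, and let $A=\bigcup_{i=1}^mt^iE$. Then $aA=A$, and for
$S=\{t,a\}$ we have $\partial A=t^mE$. Hence
$$\frac{|\partial A|}{|A|}=\frac1m,\qquad \log_2|A|=m+\log_2m.$$
So the order of magnitude in Theorem \ref{gap} is optimal, and the
constant $4$ in Corollary \ref{univ} cannot be replaced by a number
smaller than $1$.
\end{exe}

\subsection{Finite groups}

\begin{exe}
Let $P$ be a nontrivial finite group of prime exponent $p$. Since
$(g-1)^p=g^p-1=0$ in $\F_p[P]$, homogeneous elements of $L$ have $p$-th
power zero. The proof of Lemma \ref{lazard} then shows that $\lie_p(P)=L$,
which has dimension $\log_p|P|$. Theorem \ref{ineq} with $q=p$ gives, for
every generating set and every nonempty $A\subset P$,
$$\frac{|\partial A|}{|A|}\geq\frac{\log_p(|P|/|A|)}{(p-1)(\log_p|P|)^2}.$$
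\end{exe}

\end{document}
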